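\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}

\title{Einstein metrics with a projective plane at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Einstein deformations of the four irreducible symmetric spaces of noncompact type with restricted root system $A_2$. Every smooth projective plane close enough to the real, complex, quaternionic or octonionic one occurs at the infinity of a complete Einstein metric, and the metric determines the plane up to isomorphism and duality. On $SL_3(\mathbb R)/SO(3)$ the new metrics are asymptotically symmetric. This solves, for that space, the problem of Biquard and Mazzeo of extending the Graham--Lee existence theorem to higher rank.
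\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The real, complex and quaternionic hyperbolic spaces of real dimension at least four have infinite-dimensional families of Einstein deformations, parametrized by geometric structures on the sphere at infinity. This was proved by Graham and Lee \cite{GL} in the real case and by Biquard \cite{Bi} in the other two. The asymptotic dependence of the metric on its boundary structure was worked out by Fefferman and Graham \cite{FG} for conformal structures, and by Matsumoto \cite{Ma} for partially integrable almost CR structures. Our aim is to obtain deformations of the same kind for irreducible spaces of rank two.

The problem comes from Biquard and Mazzeo \cite{BM1}. They proposed that in higher rank the sphere should be replaced by the Furstenberg boundary, and that the boundary data should be curved versions of its parabolic geometry. They carried this out for products of two spaces of rank one \cite{BM2}. To our knowledge no irreducible case has been settled, and what is known there points to rigidity. Bamler \cite{Ba} proved that Einstein symmetric spaces of noncompact type without real or complex hyperbolic factors are stable under Ricci flow, for perturbations that are merely small in the supremum norm. A nontrivial Einstein deformation therefore cannot be uniformly close to the symmetric metric. The deformations found here have almost the same curvature as the symmetric metric, without being uniformly close to it.

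Let $\mathbb K=\mathbb R$, $\mathbb C$, $\mathbb H$ or $\mathbb O$, let $n=\dim_{\mathbb R}\mathbb K$, and let $X=G/K$ be the corresponding space in the list
\[
SL_3(\mathbb R)/SO(3),\quad SL_3(\mathbb C)/SU(3),\quad SL_3(\mathbb H)/Sp(3),\quad E_{6(-26)}/F_4 .
\]
It has dimension $3n+2$. Its Furstenberg boundary is the manifold $F\subset B_1\times B_2$ of incident pairs, where $B_1$ and $B_2$ are the spaces of points and lines of the projective plane over $\mathbb K$. There is a $K$-invariant splitting $TF=V_1\oplus V_2\oplus V_0$ in which $V_1$ and $V_2$ are tangent to the fibers of the projections $\pi_1$ and $\pi_2$. Let $\theta_i$ be the projection onto $V_i$. In polar coordinates $y\in F$, $t_1,t_2>0$, the symmetric metric is
\begin{equation}\label{eq:polar}
g_0=|dt|^2+\sum_{i=0}^2\sinh^2t_i\,|\theta_i|^2,\qquad
t_0=t_1+t_2,\quad |t|^2=\tfrac43(t_1^2+t_1t_2+t_2^2).
\end{equation}
It satisfies $\Ric(g_0)=-\frac{3n}2g_0$.

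An \emph{$\eps$-plane} is a submanifold $F'\subset B_1\times B_2$ which is the image of a smooth embedding of $F$ at $C^{10}$-distance at most $\eps$ from the inclusion. For small $\eps$ it is the incidence relation of a smooth projective plane (see \S\ref{sec:recover}, and \cite{McK} for background). Two planes are \emph{isomorphic} if a pair of homeomorphisms of $B_1$ and $B_2$ carries one to the other. They are \emph{dual} if this holds for a pair of homeomorphisms exchanging $B_1$ and $B_2$. When $\mathbb K=\mathbb R$, the two vertical line fields of $F'$ span a contact distribution. Thus the $\eps$-planes are then the small deformations of the parabolic geometry of $F$ that retain both fibrations.

A metric is \emph{adapted to $F'$} if it is given by formula \eqref{eq:polar} for a splitting $TF'=V_1'\oplus V_2'\oplus V_0'$ into Euclidean vector bundles, with $V_1'$ and $V_2'$ tangent to the two fibrations of $F'$. Our first result is the existence theorem.

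\begin{thm}\label{thm:exist}
There are $\eps_0,C>0$ with the following property. For every $\eps$-plane $F'$ with $0<\eps\le\eps_0$, there is a smooth complete metric $g$ on $X$ such that $\Ric(g)=-\frac{3n}2g$ and:
\begin{enumerate}
\item at every point, in a suitable orthonormal frame, the curvature tensor of $g$ differs from that of $g_0$ by at most $C\eps$;
\item after an identification of $F'$ with $F$, there is a metric $g_{F'}$ adapted to $F'$ with $|g-g_{F'}|_{g_{F'}}\le C\eps$ on $\{t_1,t_2\ge3\}$;
\item $g$ tends to $g_0$ in $C^2$ on compact sets as $\eps\to0$, and $g=g_0$ if $F'=F$.
\end{enumerate}
\end{thm}

Over the real numbers the curvature converges to that of $g_0$ in every direction, including along the walls of the Weyl chamber.

\begin{thm}\label{thm:real}
Let $\mathbb K=\mathbb R$. There is $\delta>0$ such that the bounds in (1) and (2) can be replaced by $C\eps e^{-\delta(t_1+t_2)}$ and $C\eps e^{-\delta\min(t_1,t_2)}$, respectively.
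\end{thm}

For every $\mathbb K$, the plane is an intrinsic invariant of the metric.

\begin{thm}\label{thm:recover}
If $\eps_0$ is small enough and the metrics constructed from two $\eps_0$-planes are isometric, then the planes are isomorphic or dual.
\end{thm}

It follows that the deformations are nontrivial and depend on infinitely many parameters (Corollary \ref{cor:moduli}). We do not treat other root systems, and we do not claim that every Einstein deformation of $X$ arises in this way. For $\mathbb K\ne\mathbb R$ we make no claim of decay at infinity.

Two steps of the method have analogues in \cite{Ma}. The first is to compute the Einstein tensor in a rescaled frame built from the boundary structure, where each structure function acquires a weight. In \cite[\S3]{Ma} the Levi form has weight zero and the Nijenhuis tensor has positive weight, so nonintegrable boundary data are admissible. Here the weights depend on two variables, and the structure functions with unbounded weight vanish because $V_1'$ and $V_2'$ are integrable. The second is to decide solvability from the algebraic part of the linearized Einstein operator in that frame, and to leave the remaining equations to the contracted Bianchi identity. In \cite{Ma} the algebraic part degenerates at order zero, which reflects the freedom to vary the CR structure. Here it does not, and we can solve the equation in spaces of bounded tensors. The additional difficulty is at the walls, where the potential obtained from the algebraic part need not be positive.

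Several ingredients are borrowed. The gauge is that of \cite{Bi}, and the $L^2$ estimate is Koiso's \cite{Ko}. The analysis of $K$-equivariant solutions through Casimir operators is in the spirit of \cite{Bi} and \cite{Ba}. In particular we claim no novelty for Proposition \ref{prop:liouville}, which is closely related to Bamler's heat kernel estimates, although we prove it directly. Compact almost symmetric manifolds were studied by Min-Oo and Ruh \cite{MR}.

We collect facts about $X$ and its boundary in \S\ref{sec:prelim}, and attach an approximate solution to each plane in \S\ref{sec:model}. The linear theory occupies \S\ref{sec:linear}. Theorems \ref{thm:exist} and \ref{thm:real} are proved in \S\ref{sec:exact}, and Theorem \ref{thm:recover} in \S\ref{sec:recover}.

Throughout, $\eps$ is small and the constants $C$ depend only on $\mathbb K$. We write $\Delta=-\nabla^*\nabla$, and $\Delta_L$ is the Lichnerowicz Laplacian, with leading term $\nabla^*\nabla$.

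\section{Symmetric spaces of type $A_2$ and their boundaries}\label{sec:prelim}

We use the standard structure theory \cite{He}. Let $\mathfrak g=\fk\oplus\fp$ be the Cartan decomposition, $o\in X$ the base point, $\fa\subset\fp$ a maximal abelian subspace, and $M$ its centralizer in $K$. The values of the three positive roots at $t\in\fa$ are $t_1$, $t_2$, $t_0$, and each root has multiplicity $n$. We give $\fp$ a positive multiple of the Killing form, and $\fk$ the negative of the same multiple. The multiple is chosen so that the vectors $H_i$ defined by $\langle H_i,t\rangle=t_i$ have length one. There are orthogonal decompositions
\[
\fk=\fm\oplus\fk_1\oplus\fk_2\oplus\fk_0,\qquad
\fp=\fa\oplus\fp_1\oplus\fp_2\oplus\fp_0,
\]
and orthonormal bases $k_{ij}$ of $\fk_i$ and $p_{ij}$ of $\fp_i$, with $[t,k_{ij}]=t_ip_{ij}$ and $[t,p_{ij}]=t_ik_{ij}$. Consequently
\begin{equation}\label{eq:Ad}
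\Ad(e^{-t})k_{ij}=\cosh t_i\,k_{ij}-\sinh t_i\,p_{ij}.
\end{equation}

We have $F=K/M$, and $V_i$ is the subbundle defined by $\fk_i$. The fibers of $\pi_1$ and $\pi_2$ are $n$-spheres. Polar coordinates are given by $(kM,t)\mapsto ke^to$, and \eqref{eq:polar} follows from \eqref{eq:Ad}. The coordinate $t$ is continuous on $X$, and $|t|$ is the $g_0$-distance from $o$. The map $\pi_1(y)$ extends smoothly to $\{t_2>0\}$, and $\pi_2(y)$ to $\{t_1>0\}$.

For a unit vector $a$ in the closed chamber, the Jacobi operator of $a$ has eigenvalues $0$, twice, and $-a_1^2$, $-a_2^2$, $-a_0^2$, each $n$ times. We denote this list, in increasing order, by $\Spec(a)$. It determines $a$ up to the reflection $a\mapsto\bar a$ that exchanges $a_1$ and $a_2$.

As a weight function we use $r(xK)=\log\|\Ad x\|$, $x\in G$, with the Hilbert--Schmidt norm. It is smooth, positive and $K$-invariant, and $r-t_0$ is bounded. Its derivatives of positive order are bounded, both on $(X,g_0)$ and as a function of $t$.

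Let $\tau$ be the representation of $K$ on $\mathrm{Sym}^2\fp$. For a subalgebra $\fl\subset\fk$ with orthonormal basis $e_a$, let $C_\fl=-\sum e_a^2$ be its Casimir operator.

\begin{lem}\label{lem:casimir}
On $\mathrm{Sym}^2\fp$ we have $C_\fk\le3n+2$, $C_\fm\le c_0$ and $C_{\fm\oplus\fk_i}\le c_1$, where
\[
\begin{array}{c|cccc}
n&1&2&4&8\\ \hline
c_0&0&4&8&16\\
c_1&4&6&10&20
\end{array}
\]
\end{lem}

\begin{proof}
Every element of $\fp$ is conjugate to some $t\in\fa$, and $|t_i|\le|t|$. Hence $|[k,p]|\le|k||p|$ for $k\in\fk$ and $p\in\fp$, so the weights of any $\fl$ on $\fp$ have length at most one. Consider the tensor product of irreducible modules with highest weights $\lambda$ and $\mu$. There the Casimir operator is at most its value for the highest weight $\lambda+\mu$, which is the sum of its values for $\lambda$ and $\mu$ plus $2\langle\lambda,\mu\rangle$. Therefore $C_\fl\le c$ on $\fp$ implies $C_\fl\le2c+2$ on $\mathrm{Sym}^2\fp$.

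The operator $-\sum_j(\ad k_{ij})^2$ sends $t\in\fa$ to $nt_iH_i$. It equals $1$ on $\fp_i$, since $[k_{ij},p_{il}]=\delta_{jl}H_i$. On the other two spaces $\fp_{i'}$ it equals $n/4$. Indeed, the other roots take the values $\pm\frac12$ on $H_i$, so their root spaces form a sum of two-dimensional modules for the copy of $\mathfrak{sl}_2$ spanned by $H_i,k_{ij},p_{ij}$, and there $(\ad k_{ij})^2=-\frac14$.

Thus $C_\fk=\frac{3n}2$ on $\fa$, and hence on $\fp$. By subtraction, $C_\fm\le n-1$ and $C_{\fm\oplus\fk_i}\le\max(n,\frac{5n}4-1)$ on $\fp$. This gives the table, because $\fm=0$ when $n=1$.
\end{proof}

Each of the two fibrations of a plane can be put in standard position, though not both at once.

\begin{lem}\label{lem:straighten}
An $\eps$-plane $F'$ can be identified with $F$ so that its projections become $\pi_1$ and $\pi_2\circ\Psi$, where $\Psi$ is a diffeomorphism of $F$ at $C^9$-distance at most $C\eps$ from the identity. If $n=1$, then $\Psi$ can be chosen to preserve $V_1\oplus V_2$. If $F'=F$, then $\Psi$ is the identity.
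\end{lem}

\begin{proof}
We define diffeomorphisms $\iota_i\colon F'\to F$ with $\pi_i\circ\iota_i=\pi_i$. If $n>1$, let $\iota_1(b_1,b_2)$ be the point of $F\cap(\{b_1\}\times B_2)$ nearest to $(b_1,b_2)$, and define $\iota_2$ symmetrically.

If $n=1$, the map $y\mapsto d\pi_i(V_1\oplus V_2)_y$ identifies $F$ with $\mathbb P(TB_i)$. Let $\iota_i\colon F'\to\mathbb P(TB_i)\cong F$ be the corresponding map for $F'$. It carries $V_1'\oplus V_2'$ to $V_1\oplus V_2$, since both are the inverse image of the same line under $d\pi_i$.

In either case, $\iota_i$ composed with the given embedding is $C\eps$-close to the identity in $C^9$. Identify $F'$ with $F$ by $\iota_1$ and put $\Psi=\iota_2\circ\iota_1^{-1}$.
\end{proof}

\section{Approximate solutions}\label{sec:model}

\begin{dfn}\label{dfn:sym}
A Riemannian manifold $Y$ is \emph{$\eta$-symmetric} at $x$ if some linear isometry $\fp\to T_xY$ identifies its curvature tensor $R$ with that of $g_0$ up to an error of at most $\eta$, and $|\nabla^lR|(x)\le\eta$ for $1\le l\le4$.
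\end{dfn}

Fix an $\eps$-plane, and let $\Psi$ be as in Lemma \ref{lem:straighten}. Put $s_i=\sinh t_i$ and $\Omega=F\times\{t_1,t_2\ge1\}$. A function on $\Omega$ is called $O(w)$ if it and its derivatives up to order six, for the product metric, are bounded by $Cw$. A tensor is $O(w)$ with respect to a metric if the same holds for its covariant derivatives.

The bundle $V_2'=\Psi^*V_2$ is the graph of a map $(\kappa,\nu)\colon V_2\to V_1\oplus V_0$. Likewise $\Psi_*V_1$ is the graph of a map $(\tilde\kappa,\tilde\nu)\colon V_1\to V_2\oplus V_0$. All four maps are $O(\eps)$, and $\nu=\tilde\nu=0$ when $n=1$. Choose a smooth function $\chi\colon\mathbb R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. With $\sigma=\chi(t_1)\chi(t_2)$, define
\begin{align*}
g_1&=|dt|^2+s_1^2|\theta_1-\sigma\kappa\theta_2|^2+s_2^2|\theta_2|^2+s_0^2|\theta_0-\sigma\nu\theta_2|^2,\\
g_2&=|dt|^2+s_1^2|\theta_1|^2+s_2^2|\theta_2-\sigma\tilde\kappa\theta_1|^2+s_0^2|\theta_0-\sigma\tilde\nu\theta_1|^2.
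\end{align*}
These are smooth metrics on $X$, because they equal $g_0$ outside $\Omega$. Where $\sigma=1$, the metric $g_1$ is adapted to $F'$; it will serve as $g_{F'}$. Let $\theta_i'$ and $\theta_i''$ be the forms that appear there in $g_1$ and $g_2$, respectively.

\begin{lem}\label{lem:sector}
On $\{t_1\le5\}\cup\{t_1,t_2\ge2\}$, the metric $g_1$ is $C\eps$-symmetric, and it is $C\eps e^{-t_2}$-symmetric if $n=1$. On the same set, the $g_1$-derivatives of $r$ of orders one to three are bounded, and the spectrum of the Jacobi operator of the radial vector $\partial/\partial|t|$ is within $C\eps$ of $\Spec(t/|t|)$. The same holds for $g_2$ with $t_1$ and $t_2$ exchanged.
\end{lem}

\begin{proof}
Use finitely many local sections of $K\to F$ to write the $\theta_i$ and $\theta_i'$ in components $\theta^A$ and $\theta'^A$. Each index $A$ has a type $i\in\{1,2,0\}$, and we write $s_A=s_i$. Let $c^A_{BC}$ and $c'^A_{BC}$ be the structure functions of these coframes on $F$, so that $c'-c=O(\eps)$.

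On $\Omega$, the forms $s_A\theta^A$ together with orthonormal components of $dt$ form an orthonormal coframe for $g_0$. Its structure functions are constant multiples of $\coth t_i$, and
\begin{equation}\label{eq:weights}
\frac{s_A}{s_Bs_C}\,c^A_{BC}.
\end{equation}
Since $s_A\le s_0\le Cs_1s_2$, the ratio in \eqref{eq:weights} is $O(1)$ with two exceptions: $B,C$ are of type $1$ and $A$ is not, or $B,C$ are of type $2$ and $A$ is not. In those cases $c^A_{BC}=c'^A_{BC}=0$, because $V_1$, $V_2$ and $V_2'$ are integrable. The dual frame has $O(1)$ coefficients in product coordinates. Hence a tensor whose components are $O(w)$ is $O(w)$ with respect to $g_0$.

Suppose that $t_1\le5$. Then $s_1/s_2=O(e^{-t_2})$ and $s_0/s_2=O(1)$ on $\Omega$. Therefore $g_1-g_0$ is $O(\eps)$, and it is $O(\eps e^{-t_2})$ if $\nu=0$. All assertions follow in this region.

Suppose that $t_1,t_2\ge2$. Use the coframe $s_A\theta'^A$ for $g_1$. Its structure functions are obtained by replacing $c$ with $c'$ in \eqref{eq:weights}. They and their frame derivatives thus differ from those for $g_0$ by at most $C\eps$. The components of $\nabla^lR$ are universal polynomials in these quantities, and the radial vector has the same components in the two frames. This proves everything except the improved bound.

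For $n=1$, the Maurer--Cartan equation of $SO(3)$ reads $d\theta_0=-\frac12\theta_1\wedge\theta_2$, together with its cyclic permutations. Since $\theta_1'=\theta_1-\kappa\theta_2$, we get
\begin{gather*}
d\theta_0=-\tfrac12\theta_1'\wedge\theta_2,\qquad
d\theta_2=-\tfrac12\theta_0\wedge\theta_1'-\tfrac12\kappa\,\theta_0\wedge\theta_2,\\
d\theta_1'=-\tfrac12\theta_2\wedge\theta_0-d(\kappa\theta_2).
\end{gather*}
The nonzero components of $c'-c$ are therefore multiplied in \eqref{eq:weights} by $1/s_0$, $1/s_2$ or $s_1/(s_0s_2)$, each of which is $O(e^{-t_2})$. The structure functions of $g_0$ depend only on $t$, so their derivatives are the same in both frames. The improved bound follows.
\end{proof}

We now match $g_1$ with $g_2$ in the middle of the chamber. Write $\Psi^*\theta''^A=\sum_BP^A_B\theta'^B$, where $P=I+O(\eps)$. The map $\Psi$ carries the summands of types $1$ and $2$ for $\theta'$ to those for $\theta''$. Hence the only off-diagonal blocks of $P$ have $B$ of type $0$.

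When $n=1$, write the diagonal entries of $P$ as $e^{u_1}$, $e^{u_2}$, $e^{u_0}$; they are globally defined on $F$. Pulling back $d\theta_0=-\frac12\theta_1''\wedge\theta_2''$ and reducing modulo $\theta_0$ gives $u_0=u_1+u_2$. Thus the $u_i$ are the root values of a map $u\colon F\to\fa$. When $n>1$, put $u=0$. Fix a metric on $F$, let $\Psi_s(y)=\exp_y(s\exp_y^{-1}\Psi(y))$, and define
\[
\Phi(y,t)=\bigl(\Psi_{\sigma(t)}(y),\;t-\sigma(t)u(y)\bigr).
\]
This map is uniformly $C^1$-close to the identity in the product metric, and equals the identity outside $\Omega$. It therefore defines a diffeomorphism of $X$.

\begin{lem}\label{lem:match}
On $\{t_1,t_2\ge3\}$, the tensor $\Phi^*g_2-g_1$ is $O(\eps)$ with respect to $g_1$. If $n=1$, it is $O(\eps e^{-\min(t_1,t_2)})$.
\end{lem}

\begin{proof}
Here $\sigma=\sigma\circ\Phi=1$. Express the pullback of the orthonormal coframe of $g_2$ in that of $g_1$. The entries in the directions of $F$ are $P^A_B\sinh(t_A-u_A)/s_B$. In the off-diagonal blocks $s_B=s_0$, so these are $O(\eps e^{-\min(t_1,t_2)})$. The diagonal blocks are $I+O(\eps)$, and for $n=1$ they are
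\[
e^{u_i}\sinh(t_i-u_i)/\sinh t_i=1+O(\eps e^{-2t_i}).
\]
Finally $\Phi^*dt=dt-du$, and the components of $du$ are $O(\eps e^{-\min(t_1,t_2)})$.
\end{proof}

Let $\zeta$ be a smooth function of $t_2-t_1$ with values in $[0,1]$, equal to $1$ for $t_2-t_1\ge1$ and to $0$ for $t_2-t_1\le-1$. Our approximate solution is
\[
\hat g=\zeta g_1+(1-\zeta)\Phi^*g_2 .
\]
It is smooth on $X$, since both metrics equal $g_0$ near the walls.

\begin{prop}\label{prop:model}
The metric $\hat g$ is complete and has the following properties.
\begin{enumerate}
\item It is $C\eps$-symmetric everywhere, and $C\eps e^{-r/2}$-symmetric if $n=1$.
\item On $\{t_2\ge t_1-2\}\cup\{t_1,t_2\ge3\}$ we have $\hat g-g_1=O(\eps)$. On $\{t_1\ge t_2-2\}$ we have $\hat g-\Phi^*g_2=O(\eps)$.
\item The $\hat g$-derivatives of $r$ of orders one to three are bounded by $C$.
\end{enumerate}
\end{prop}

\begin{proof}
On any fixed compact set, $g_1$ and $\Phi^*g_2$ are within a multiple of $\eps$ of $g_0$ in $C^6$. Outside such a set, the strip $|t_1-t_2|\le2$ is covered by Lemma \ref{lem:match}. This proves (2).

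The set in Lemma \ref{lem:sector} contains $\{t_2\ge t_1-3\}$, on which $t_2\ge r/2-C$. The symmetric statement holds for $g_2$, and $\Phi$ moves $t$ by at most $C\eps$. Thus (1) follows from Lemmas \ref{lem:sector} and \ref{lem:match}.

The function $r\circ\Phi^{-1}-r$ vanishes outside $\Omega$ and is $O(\eps)$ on $\Omega$. So (3) follows from (2) and Lemma \ref{lem:sector}. Since $r$ is proper, (3) implies completeness.
\end{proof}

\section{The linearized Einstein operator}\label{sec:linear}

For any metric, let $L=\Delta_L+3n$, acting on symmetric $2$-tensors. On the symmetric space, the curvature term of $\Delta_L$ is $-C_\fk$. Hence
\begin{equation}\label{eq:L}
L=\nabla^*\nabla-2\mathring R=\nabla^*\nabla+3n-C_\fk\qquad\text{on }(X,g_0),
\end{equation}
where $\mathring R$ is the curvature action normalized by $\mathring Rg_0=\Ric$. Lemma \ref{lem:casimir} gives $\mathring R\le1$. For compactly supported $h$, integration by parts and the Ricci identity give
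\[
\int|\nabla h|^2\ge\int\nabla_ih_{jk}\nabla_jh_{ik}
=\int\Bigl(|\operatorname{div}h|^2+\tfrac{3n}2|h|^2+\langle\mathring Rh,h\rangle\Bigr).
\]
This is Koiso's inequality \cite{Ko}, and it implies
\begin{equation}\label{eq:koiso}
\int\langle Lh,h\rangle\ge\bigl(\tfrac{3n}2-1\bigr)\int|h|^2 .
\end{equation}

\begin{prop}\label{prop:liouville}
Let $\lambda\ge0$. Every bounded solution of $(L+\lambda)h=0$ on $(X,g_0)$ is zero.
\end{prop}

\begin{proof}
By homogeneity it suffices to prove $h(o)=0$. We average $h$ over $K$, derive a scalar differential inequality for the norm of the average, and deduce that it is square integrable.

Regard $h$ as a function $G\to\mathrm{Sym}^2\fp$ with $h(xk)=\tau(k)^{-1}h(x)$. Define an endomorphism-valued function by
\[
\Gamma(x)v=\int_K\langle v,h(k^{-1})\rangle\,h(k^{-1}x)\,dk .
\]
Its columns are bounded solutions of the same equation. Moreover $\tr\Gamma(1)=|h(o)|^2$ and $\Gamma(kxk')=\tau(k')^{-1}\Gamma(x)\tau(k)^{-1}$. Thus the Hilbert--Schmidt norm $w=|\Gamma|$ is a bounded $K$-invariant function on $X$.

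We compute at $x=e^t$ with $t$ regular. Put $A=\tau(k_{ij})\Gamma$, $B=\Gamma\tau(k_{ij})$ and $S_i=\cosh^{-2}(t_i/2)$. By \eqref{eq:Ad}, $\nabla_{p_{ij}}\Gamma=(B-\cosh t_i\,A)/\sinh t_i$. Consequently
\begin{equation}\label{eq:angular}
|\nabla_{p_{ij}}\Gamma|^2-|A|^2
=\frac{|A|^2+|B|^2-2\cosh t_i\langle A,B\rangle}{\sinh^2t_i}
\ge-\frac{S_i}2\bigl(|A|^2+|B|^2\bigr).
\end{equation}
Let $m=\langle C_\fm\Gamma,\Gamma\rangle$. Since $\Gamma(e^t)$ commutes with $\tau(M)$, Lemma \ref{lem:casimir} shows that both $\sum_j|A|^2$ and $\sum_j|B|^2$ are at most $c_1w^2-m$, and that $0\le m\le c_0w^2$.

The gradient of $w$ lies in $\fa$, so $|dw|$ is bounded by the norm of the derivatives of $\Gamma$ along $\fa$. Put $\Sigma=S_1+S_2+S_0$. Expanding $\Delta|\Gamma|^2$ and using \eqref{eq:L} and \eqref{eq:angular}, we obtain
\[
w\Delta w\ge3nw^2-m-\Sigma(c_1w^2-m)
\]
where $w>0$. Hence
\begin{equation}\label{eq:sub}
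\Delta w\ge Uw,\qquad U=3n-c_0\max(0,1-\Sigma)-c_1\Sigma .
\end{equation}
By continuity, \eqref{eq:sub} holds on the walls too, wherever $w>0$.

We construct two positive functions satisfying $\Delta\psi<U\psi$ outside a compact set. By symmetry it is enough to check this as $t_2\to\infty$, uniformly in $t_1$; the symbol $o(1)$ refers to this limit. Write $S=S_1$. The table in Lemma \ref{lem:casimir} gives $U\ge U_*-o(1)$, where
\[
U_*=3-4S\quad(n=1),\qquad U_*=2-2S\quad(n\ge2).
\]

Let $f$ be a smooth positive even function on $\mathbb R$, and suppose that $\ell=f'/f$ satisfies $\ell\to-q$ and $\ell'\to0$ at $+\infty$. The Weyl-invariant product $\psi=f(t_1)f(t_2)f(t_0)$ is smooth on $X$. The radial part of $\Delta$ is $\Delta_\fa+n\sum_i\coth t_i\,\partial_{H_i}$. The vector $H_2+H_0$ is orthogonal to $H_1$ and has squared length $3$, and $\coth t_1\,(\ell(t_0)-\ell(t_2))=o(1)$. It follows that
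\begin{equation}\label{eq:product}
\frac{\Delta\psi}{\psi}=\frac{Df}{f}(t_1)+3q(q-n)+o(1),\qquad Df=f''+n\coth t\,f' .
\end{equation}
For powers of $S=\cosh^{-2}(t/2)$, direct differentiation gives
\[
D(S^q)=\bigl(q(q-n)-q(q-\tfrac{n-1}2)S\bigr)S^q .
\]

First take $f=S^{2n/3}$, and call the product $\psi_-$. Then
\[
U-\frac{\Delta\psi_-}{\psi_-}\ge U_*+\frac{8n^2}9+\frac{n(n+3)}9S-o(1)\ge\frac13-o(1).
\]
The volume density is $\prod_is_i^n$, and $\psi_-^2\prod_i s_i^n\le Ce^{-2nt_0/3}$. So $\psi_-\in L^2(X)$.

Next take $f=1+2S^2$, for which $q=0$ in \eqref{eq:product}. If $n=1$, then $U_*f-Df=3-4S+2S^2\ge1$. If $n\ge2$, then
\[
U_*f-Df\ge2-2S+2S^2\bigl((2n-4)(1-S)+(n+1)S\bigr)\ge2-2S+6S^3\ge1 .
\]
The product $\psi$ therefore satisfies $U-\Delta\psi/\psi\ge\frac13-o(1)$. Since $d\log\psi$, $dr$ and $\Delta r$ are bounded, $\psi_+=e^{\gamma r}\psi$ is still a strict supersolution near infinity for small $\gamma>0$. It tends to infinity.

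Choose a ball outside which both strict inequalities hold, and choose $b$ with $w\le b\psi_-$ on its boundary. For $b'>0$, the ratio $w/(b\psi_-+b'\psi_+)$ tends to zero at infinity. By \eqref{eq:sub}, it cannot have a positive local maximum outside the ball, so it is at most one there. Letting $b'\to0$ shows that $w\in L^2$. Applying \eqref{eq:koiso} to cutoffs of the columns of $\Gamma$ now gives $\Gamma=0$, and hence $h(o)=0$.
\end{proof}

Now let $(Y,g)$ be complete and $\eta$-symmetric everywhere. Identify $T_xY$ with $\fp$ as in Definition \ref{dfn:sym}. In a frame parallel along the geodesics from $x$, the curvature components at distance $\rho$ differ from those of $g_0$ by at most $(1+\rho)\eta$. The Jacobi equation and its derivatives then show that, on each fixed ball in $\fp$, the pullback $\exp_x^*g$ is bounded in $C^4$ and tends uniformly to $\exp_o^*g_0$ as $\eta\to0$. The convergence therefore holds in $C^3$.

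Fix $0<\alpha<1$. We define H\"older norms on $Y$ by pulling back to the unit balls in the tangent spaces and taking the supremum over $x$. The interior Schauder estimates then have uniform constants, and no bound on the injectivity radius is needed.

\begin{prop}\label{prop:inverse}
If $\eta$ is small enough, then $L\colon C^{2,\alpha}(Y)\to C^{0,\alpha}(Y)$ is an isomorphism whose inverse has norm at most $C$.
\end{prop}

\begin{proof}
Choose $\Lambda$ so that the zeroth-order term of $L+\Lambda$ is at least $1$ whenever $\eta\le1$. We claim that, for small $\eta$,
\begin{equation}\label{eq:apriori}
\|h\|_{C^{2,\alpha}}\le C\|(L+\lambda)h\|_{C^{0,\alpha}},\qquad0\le\lambda\le\Lambda .
\end{equation}
Suppose not. By the Schauder estimates, there are $\eta_j\to0$, manifolds $Y_j$, numbers $\lambda_j\to\lambda$ and tensors $h_j$, bounded in $C^{2,\alpha}$, with $\sup|h_j|=1$ and $(L+\lambda_j)h_j\to0$. Choose $x_j$ with $|h_j(x_j)|\ge\frac12$, and pull back by $\exp_{x_j}$. A subsequence converges locally in $C^2$ to a nonzero bounded solution on $(X,g_0)$. This contradicts Proposition \ref{prop:liouville}.

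Given $f\in C^{0,\alpha}$, solve the Dirichlet problem for $(L+\Lambda)h=f$ on an exhaustion of $Y$. The maximum principle gives $\sup|h|\le\sup|f|$, so a subsequence converges to a solution in $C^{2,\alpha}(Y)$. Thus $L+\Lambda$ is surjective. The method of continuity and \eqref{eq:apriori} finish the proof.
\end{proof}

\section{Exact solutions}\label{sec:exact}

\begin{proof}[Proof of Theorems \ref{thm:exist} and \ref{thm:real}]
By Proposition \ref{prop:model}, we can apply Proposition \ref{prop:inverse} to $(X,\hat g)$. If $n>1$, put $\delta=0$. If $n=1$, observe that $e^{\delta r}Le^{-\delta r}-L$ has norm at most $C\delta$ from $C^{2,\alpha}$ to $C^{0,\alpha}$, by Proposition \ref{prop:model}(3). We can therefore fix $\delta\in(0,\frac12]$, independently of the plane, such that
\[
L\colon e^{-\delta r}C^{2,\alpha}\to e^{-\delta r}C^{0,\alpha}
\]
still has a uniformly bounded inverse. Norms below are taken in these spaces.

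For a metric $g$, let $\mathcal B_gh=-\operatorname{div}_gh+\frac12d\tr_gh$, and let $\mathcal D_g$ be the symmetrized covariant derivative on $1$-forms. With $g=\hat g+h$, consider
\[
\mathcal F(h)=\Ric(g)+\tfrac{3n}2g+\mathcal D_g\mathcal B_{\hat g}h .
\]
The linearization of the Ricci tensor is $\frac12\Delta_L-\mathcal D\mathcal B$. Hence $\mathcal F(h)=\mathcal F(0)+\frac12Lh+Q(h)$, where $Q(0)=0$ and, for small $h$ and $h'$,
\[
\|Q(h)-Q(h')\|\le C(\|h\|+\|h'\|)\|h-h'\| .
\]
Proposition \ref{prop:model}(1) gives $\|\mathcal F(0)\|\le C\eps$. By the contraction principle, $\mathcal F(h)=0$ has a solution with $\|h\|\le C\eps$. It is smooth by elliptic regularity. The metric $g$ is complete, has bounded curvature, and satisfies $\Ric(g)\le-g$.

Put $\beta=\mathcal B_{\hat g}h$ and apply $\mathcal B_g$ to $\mathcal F(h)=0$. The contracted Bianchi identity gives
\[
0=2\mathcal B_g\mathcal D_g\beta=\nabla^*\nabla\beta-\Ric(\beta).
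\]
Thus $\Delta|\beta|^2\ge2|\beta|^2$. Since $\beta$ is bounded, the Omori--Yau maximum principle \cite{Ya} yields $\beta=0$. So $g$ is Einstein.

The stated estimates follow, with $g_{F'}=g_1$, from $\|h\|\le C\eps$, Proposition \ref{prop:model} and Lemma \ref{lem:match}. On compact sets $\hat g\to g_0$ as $\eps\to0$. If $F'=F$, then $\hat g=g_0$ and $h=0$.
\end{proof}

\section{Recovering the plane from the metric}\label{sec:recover}

We first record some properties of the metric $g$ just constructed. Both $g_1$ and $g_2$ dominate $|dt|^2$, and $t-t\circ\Phi=\sigma u$ has differential at most $C\eps$. Hence $t$ is $(1+C\eps)$-Lipschitz for $g$. We can join $o$ to $x$ by a radial segment if $t_2\ge t_1$, and by the inverse image under $\Phi$ of a radial segment otherwise. By Proposition \ref{prop:model}(2), this gives
\begin{equation}\label{eq:dist}
(1-C\eps)|t(x)|\le\dist_g(o,x)\le(1+C\eps)|t(x)|+C .
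\end{equation}

On $\{|t|\ge1\}$, let $N$ be the radial vector where $t_2\ge t_1$, and its pullback by $\Phi$ elsewhere. Both $|N|_g$ and $d|t|(N)$ are within $C\eps$ of $1$. By Lemma \ref{lem:sector}, the spectrum of the Jacobi operator of $N$ is within $C\eps$ of $\Spec(t/|t|)$.

Finally, the formulas for $g_1$ and $g_2$ show that
\begin{equation}\label{eq:contract}
\begin{aligned}
|dy|_g&\le Ce^{-\min(t_1,t_2)}&&\text{on }\{t_1,t_2\ge3\},\\
|d\pi_1|_g&\le Ce^{-t_2}&&\text{on }\{t_2\ge t_1+3\},\\
|d(\pi_2\circ\Phi)|_g&\le Ce^{-t_1}&&\text{on }\{t_1\ge t_2+3\}.
\end{aligned}
\end{equation}
Here $\pi_2\circ\Phi=\pi_2(\Psi(y))$ wherever $t_1,t_2\ge2$.

Let $g$ and $g'$ come from two $\eps$-planes, and let $f\colon(X,g)\to(X,g')$ be an isometry. Primes on $\Phi$ and $\Psi$ will refer to the second plane. Write $\mathcal C_\lambda=\{t:\min(t_1,t_2)\ge\lambda|t|\}$.

\begin{lem}\label{lem:type}
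Suppose that $\eps$ is small enough, independently of $f$. Then, for $y\in F$ and $t\in\mathcal C_{1/50}$ with $|t|$ sufficiently large, the vector $t(f(y,t))$ is within $|t|/200$ of $t$ or of $\bar t$.
\end{lem}

\begin{proof}
Let $c(s)=(y,sa)$, where $a\in\mathcal C_{1/50}$ is a unit vector. For large $s$, the speed of $c$ is within $C\eps$ of $1$, and the Jacobi spectrum of $\dot c$ is within $C\eps$ of $\Spec(a)$. Put $\rho(s)=|t(f(c(s)))|$. Applying \eqref{eq:dist} to both metrics gives $|\rho(s)-s|\le C\eps s$ for large $s$, uniformly in $y$ and $a$. By the mean value theorem, there is $s'\in[s,(1+\sqrt\eps)s]$ with $\dot\rho(s')\ge1-C\sqrt\eps$.

The gradient of $|t|$ has length at most $1+C\eps$. Therefore both $f_*\dot c(s')$ and $N$ are within $C\eps^{1/4}$ of this gradient. Let $a'$ be the unit vector in the direction of $t(f(c(s')))$. Since $f$ preserves Jacobi operators, $\Spec(a')$ is within $C\eps^{1/4}$ of $\Spec(a)$.

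The map $\Spec$ is continuous on a compact arc and is injective modulo reflection. For small $\eps$, it follows that $a'$ is within $1/400$ of $a$ or $\bar a$. Between $s$ and $s'$, the vector $t\circ f\circ c$ moves by at most $2\sqrt\eps\,s$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recover}]
By Lemma \ref{lem:type} and \eqref{eq:contract}, the map $t\mapsto y(f(y,t))$ has differential at most $Ce^{-|t|/100}$ far out in $\mathcal C_{1/50}$. As $|t|\to\infty$ in this cone, it therefore converges, uniformly in $y$, to a point $\phi(y)$. The map $\phi\colon F\to F$ is continuous.

The same construction applies to $f^{-1}$. Both $f$ and $f^{-1}$ send the far part of $F\times\mathcal C_{1/20}$ into $F\times\mathcal C_{1/50}$. By uniform convergence, the two limit maps are mutually inverse. Thus $\phi$ is a homeomorphism.

Let $a$ be the unit vector of the chamber with $a_1=1/20$, so that $a_2>4/5$. By Lemma \ref{lem:type} and connectedness, either $t(f(y,sa))$ is within $s/200$ of $sa$ for all $y$ and all large $s$, or the same holds with $s\bar a$.

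Suppose that $\pi_1(y)=\pi_1(\tilde y)$. Join $(y,sa)$ to $(\tilde y,sa)$ by decreasing $t_1$ to $3$, moving along the fiber of $\pi_1$, and increasing $t_1$ again. The middle part has bounded length, so for large $s$ the total length is at most
\[
(1+C\eps)\frac4{\sqrt3}\cdot\frac s{20}+C\le\frac s8 .
\]
Along the image of this path, $t$ stays within $s/5$ of $sa$ or of $s\bar a$.

In the first case, $t_1\le s/4$ and $t_2\ge s/2$ on the image. By \eqref{eq:contract}, $\pi_1$ varies there by at most $Cse^{-s/2}$. Letting $s\to\infty$ gives $\pi_1(\phi(y))=\pi_1(\phi(\tilde y))$. In the second case we use $\pi_2\circ\Phi'$ instead, and find that $\phi(y)$ and $\phi(\tilde y)$ lie in one fiber of $\pi_2\circ\Psi'$.

So $\phi$ maps all fibers of $\pi_1$ into fibers of one fixed fibration of the second plane. Starting from $\bar a$ and decreasing $t_2$, we obtain the same conclusion for the fibers of $\pi_2\circ\Psi$. A continuous injection between $n$-spheres is surjective, so fibers are mapped onto fibers. The two fibers through a point are distinct, so the two fibrations go to different fibrations. Hence $\phi$ induces an isomorphism or a duality.
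\end{proof}

\begin{cor}\label{cor:moduli}
For every $\eps\in(0,\eps_0]$, some $\eps$-plane gives a metric that is not isometric to $g_0$. Moreover, no smooth finite-dimensional family of $\eps$-planes accounts for all the isometry classes obtained.
\end{cor}

\begin{proof}
We first check that an $\eps$-plane is a smooth projective plane. In the classical plane, the line joining two points is the unique solution of two incidence conditions, and it is nondegenerate. Replace the second condition by the difference of the two, divided by the distance between the points. The system then extends, still with a unique nondegenerate solution, to the compact oriented blow-up of $B_1\times B_1$ along the diagonal. This property persists under $C^2$-small perturbations. The same holds for intersections of lines.

The four classical planes are self-dual and satisfy the little Desargues theorem \cite{S}. Choose a nondegenerate instance of its configuration. Move $F$ slightly, only near the incident pair that expresses the conclusion, so that this pair ceases to be incident. The theorem fails in the resulting plane. The first assertion follows from Theorem \ref{thm:recover}.

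For the second assertion we use the theorem of B\"odi and Kramer \cite{BK} that a continuous isomorphism of smooth projective planes is smooth. At a fixed point of $F$, the $k$-jets of $3n$-dimensional submanifolds through that point form a manifold of dimension $n\binom{3n+k}k-n$. All jets near that of $F$ are realized by $\eps$-planes.

Now consider a family of planes with $p$ parameters. A jet of a plane isomorphic or dual to a member of the family is determined by that member, one of its points, and the $k$-jets of two local diffeomorphisms in dimension $2n$. Such jets lie in a smooth image of a manifold of dimension at most $p+3n+4n\binom{2n+k}k$. For large $k$ this image has measure zero. Theorem \ref{thm:recover} completes the proof.
\end{proof}

\end{document}
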